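# Exponents of Diophantine approximation in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point of $\mathbf R^3$ has six exponents, three ordinary and three uniform, which measure its approximation by rational points, lines and planes. Laurent asked for their joint spectrum. We give a finite necessary and sufficient criterion for a real sextuple to belong to it. The criterion involves a few explicit functions of one variable, iterated an explicitly bounded number of times. In particular, membership is decidable for algebraic sextuples. The number of iterations cannot be bounded by an absolute constant.

## 1. Introduction and results.

Let $\Theta$ be a point of $\mathbf R^3\subset\mathbf P^3(\mathbf R)$ lying on no rational plane. For $d=0,1,2$, consider the inequalities
$$H(L)\le Q,\qquad H(L)\,\mathrm{dist}(\Theta,L)\le Q^{-\omega},$$
where $L$ is a rational linear subvariety of dimension $d$ and height $H(L)$. Denote by $\omega_d(\Theta)$ the supremum of the $\omega$ for which they are solvable for arbitrarily large $Q$. Define $\hat\omega_d(\Theta)$ likewise, requiring a solution for every large $Q$ (see [1, 5, 11]). We study the set $\Sigma\subset\mathbf R^6$ of finite values of $(\omega_0,\omega_1,\omega_2,\hat\omega_0,\hat\omega_1,\hat\omega_2)$. The full spectrum is its closure in $[0,\infty]^6$ (Section 8).

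Laurent [4] determined the analogous set in dimension two and proposed the present case as the next one. Several projections of $\Sigma$ are known.

- Roy [11] found the spectrum of $(\omega_0,\omega_1,\omega_2)$.
- Marnat [6] found that of $(\hat\omega_0,\hat\omega_2)$.
- Jarník's problem [3] of bounding $\omega_d$ from below in terms of $\hat\omega_d$ was solved for $d=0,2$ by Moshchevitin [8] and Schmidt and Summerer [15]; see [7] for higher dimensions. For $d=1$, Rivard-Cooke proved the optimal bound $\omega_1\ge\hat\omega_1^2$ (see [10]).

The parametric geometry of numbers [14, 12] turns Laurent's question into a problem on infinite piecewise linear trajectories, which is recorded as open in [10]. We solve it by a finite criterion.

Let $v=(v_0,v_1,v_2)$ and $w=(w_0,w_1,w_2)$ be triples of positive numbers with $v_2\ge3$ and $w_0<1$. Put
$$\alpha=w_2-1,\qquad \beta=w_1,\qquad \gamma=\frac{w_0}{1-w_0}.$$
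We shall see that the uniform exponents of a point with $\omega_2<\infty$ satisfy $w_0<1$ and
$$\beta\ge1,\qquad \alpha\ge2\beta,\qquad 2\gamma\ge\beta,\qquad 0<\gamma+1-\beta\le\beta/\alpha. \tag{1}$$
Inequalities of this kind go back to German [2], and we claim no novelty for them. If $\beta=1$, they force $w=(1/3,1,3)$. By [11, Theorems 2.2 and 2.3], $(v,w)$ then lies in $\Sigma$ exactly when
$$v_0\ge\frac13,\qquad \frac{v_1}{v_1+2}\le v_0\le\frac{2v_1-1}3,\qquad \frac{2v_2}{v_2+3}\le v_1\le\frac{v_2-1}2 .$$
**In both theorems below we assume (1) and $\beta>1$, and we fix an integer $N\ge 8+18\log v_2/\log\beta$.**

For $x\ge1$, set
$$\zeta(x)=\max\{\alpha-x,\ \beta+(\beta-1)x,\ \gamma(1+x),\ x\},\qquad \varphi(x)=\zeta(x)/x .$$
By (1), the four terms dominate in this order, with breaks at
$$x_1=\frac\alpha\beta-1\ \le\ x_2=\frac{\beta-\gamma}{\gamma+1-\beta}\ \le\ x_3=\frac{\gamma}{1-\gamma},$$
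where $x_3=\infty$ if $\gamma\ge1$. Let $\eta$ be the inverse of the increasing function $\zeta|_{[x_1,\infty)}$, and write $t^+=\max(t,x_1)$.

We identify a quadruple $0<P_1\le\dots\le P_4$, up to scaling, with its triple of ratios $(x,l,y)=(P_2/P_1,P_3/P_2,P_4/P_3)$. Put
$$F_0=\frac{P_4}{P_1+P_2+P_3},\qquad F_1=\frac{P_3+P_4}{P_1+P_2},\qquad F_2=\frac{P_2+P_3+P_4}{P_1},$$
$$\mathcal O=\{F_d\le v_d\ \ (d=0,1,2)\},\qquad K=\{(x,l,y)\in\mathcal O:\ l\ge\varphi(x),\ y\ge\varphi(l)\}.$$
In the coordinates $P_i/P_1$, the set $K$ is a compact convex polytope. For $t\ge1$, define a closed interval $E(t)$, possibly empty, and a number $M(t)$ by
$$E(t)=\{x:\ (x,l,y)\in K\text{ for some }l\text{ and some }y\ge\varphi(t)\},$$
$$M(t)=\max\big(\{t^+\}\cup\{\eta(ly):\ (x,l,y)\in K,\ x\ge t\}\big).$$
For $x\ge x_1$, let $h(x)$ be the largest $z\ge x$ satisfying
$$\zeta(z)\le\min\Big\{v_1(1+x)-\zeta(x),\ \ \frac{v_0(1+v_1)}{1+v_0}(1+x),\ \ v_0(1+x+z)\Big\},\tag{2}$$
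with $h(x)=x$ if there is none. Finally, with exponents denoting iteration, put
$$R(t)=[t,M(t)]\ \cup\ \bigcup_{k=1}^N\big[\zeta^k(t^+),\,h^k(M(t))\big].$$

Call a pair $(\xi,\theta)$ *recurrent* if $1\le\xi\le x_1$, $\xi\le\theta\le M(\xi)$, and the following hold.

- **(R1)** $R(t)$ meets $E(t)$ for every $t\in[\xi,\theta]$.
- **(R2)** $R(\xi)\cap E(\theta)$ contains a number $\tau\ge x_2$.
- **(R3)** If $\theta<x_1$, then $[\zeta^k(x),h^k(x)]$ meets $E(\theta)$ for some $x\in R(\xi)\cap[x_1,x_2]$ and some $0\le k\le N$.

The first theorem solves Jarník's problem for all six exponents at once.

**Theorem 1.** *There exists $\Theta$ with $\hat\omega_d(\Theta)=w_d$ and $\omega_d(\Theta)\le v_d$ for $d=0,1,2$ if and only if there exists a recurrent pair.*

Equality in the ordinary exponents needs one more finite condition. A *state* is a triple $0<a\le b\le c$, with *abscissa* $b/a$ and *ordinate* $c/b$. We identify proportional states. There are two kinds of moves $(a,b,c)\to(a',b',c')$, both with $b'\ge b$.

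- A *slide* has $a'=a$ and $c'=c$.
- A *jump* is labelled *upper* or not, and *lower* or not. We require $b'\ge c$ if it is upper, and $c'=c$ otherwise. We require $a'\ge b$ if it is lower, and $a'=a$ otherwise.

The *peak* of a jump is $(a,b,b',c')$. Besides the values $F_d$ at the peak, we attach to the jump the numbers
$$F_0^+=\frac{c'}{a+b+\min(b',c)},\qquad F_1^+=F_1,\qquad F_2^+=\frac{\max(a',b)+b'+c'}a .$$
A *chain* is a succession of moves. It is *admissible* if all its states $(x,y)$ have $y\ge\varphi(x)$ and all its peaks lie in $\mathcal O$.

A *stage* is a finite chain whose first move is its only upper jump. A *block* is a finite succession of stages of which the last, and no other, contains a lower jump. The *origin* and the *end* of a stage or block are its first and last abscissas. The *pivot* of a block is the origin of its last stage; it is at least the origin of the block.

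**Theorem 2.** *The sextuple $(v,w)$ lies in $\Sigma$ if and only if there is a recurrent pair $(\xi,\theta)$ with the following property. For each $d=0,1,2$, there is an admissible chain of five blocks, each with at most $N$ jumps, such that:*

1. *the origins and ends of the blocks lie in $[\xi,M(\xi)]$;*
2. *in each block, the pivot or the end is at most $\theta$;*
3. *some jump of the third block has $F_d^+\ge v_d$.*

**Corollary 1.** *For every integer $n$, the part of $\Sigma$ where $w_1\ge1+1/n$ and $v_2\le n$ is an effectively computable semi-algebraic set. It is decidable whether a sextuple of real algebraic numbers lies in $\Sigma$.*

Here is a simple explicit consequence.

**Corollary 2.** *If $\hat\omega_1(\Theta)=\beta<\infty$, then $1+\omega_2(\Theta)\ge\big(\beta+\sqrt{\beta^2-\beta+1}\big)^2$. Equality occurs for every $\beta\ge1$.*

In dimension two, all spectra are semi-algebraic [13]. Non-semi-algebraic spectra were constructed in [9] for exponents designed for that purpose. The next result shows that no finite list of polynomial inequalities can replace our criterion.

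**Corollary 3.** *The projection of $\Sigma$ on $(\hat\omega_1,\omega_1,\omega_2)$ is not semi-algebraic. Hence neither is $\Sigma$.*

The proof reduces the problem to a dynamics on the abscissa alone. Necessity then follows by compactness. For sufficiency, the difficulty is that the set of abscissas which can really be reached has holes which $R(t)$ ignores. We show in Section 5 that one further stage fills every such hole.

## 2. Chains.

A *proper $4$-system* is a continuous piecewise linear map $P:[q_0,\infty)\to\mathbf R^4$ with the following properties.

- We have $0\le P_1\le\dots\le P_4$ and $\sum P_i(q)=q$, and $P_1$ is unbounded.
- On each linear piece, one component rises and the others are constant.
- When the rising index changes from $i$ to $j>i$, we have $P_i=\dots=P_j$.

By Roy's theorem [12], in the form of [11, Proposition 3.1] and [13, Theorem 2.2], the sextuples of exponents of points $\Theta$ are exactly those given by
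$$\omega_d=\limsup_{q\to\infty} F_d(P(q)),\qquad \hat\omega_d=\liminf_{q\to\infty} F_d(P(q))$$
for proper $4$-systems $P$. We cut such a system at the meetings of two consecutive components, a familiar device (compare [10, 15]).

For a state $(x,y)$, put
$$U_0=\frac{xy}{1+x},\qquad U_1=\frac{x(1+y)}{1+x},\qquad U_2=x(1+y).$$
The condition $y\ge\varphi(x)$ means $U_0\ge\gamma$, $U_1\ge\beta$, $U_2\ge\alpha$.

**Lemma 1.** *A real sextuple $(v,w)$ lies in $\Sigma$ if and only if $w_0<1$ and there is an infinite chain with $a\to\infty$ along which*
$$\liminf(U_0,U_1,U_2)=(\gamma,\beta,\alpha),\qquad \limsup F_d\le v_d\le\limsup F_d^+\quad(d=0,1,2).$$

*Proof.* Take a proper system with $F_2$ bounded. Consider the times at which the rising index passes from $\{1,2\}$ to $\{3,4\}$. At two consecutive such times, $P$ has the forms $(a,b,b,c)$ and $(a',b',b',c')$. In between, the top pair rises first, up to $(a,b,b',c')$, and the bottom pair rises afterwards.

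If $c'>c$, then $P=(a,b,c,c)$ when $P_4$ first moves, so $b'\ge c$. If $a'>a$, then $P=(a',a',b',c')$ when $P_1$ last moves, so $a'\ge b$. We thus obtain a chain of jumps.

Along the system we have
$$F_0\ge U_0/(1+U_0),\qquad F_1\ge U_1,\qquad F_2\ge1+U_2,$$
where $U_d$ refers to the first state before the peak and to the second state after it. Equality holds at $(a,b,c,c)$, at $(a,b,b,c)$ and at $(a',a',b',c')$ respectively. Moreover, $U_0$ can increase only at upper jumps, and $U_2$ can decrease only at lower jumps. This gives the three lower limits, and $w_0<1$.

The function $F_0$ increases only while $P_4$ rises, and $F_2$ decreases only while $P_1$ rises. The function $F_1$ is maximal at the peaks. So the local maxima of $F_d$ are at most $F_d^+$, which gives the remaining inequalities.

Conversely, we follow a given chain by raising components. A slide is a joint rise of $P_2$ and $P_3$. A jump is followed in two phases.

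- If it is upper, choose $m\in[c,b']$. Raise $P_3$ to $c$, then $P_3,P_4$ jointly to $m$, then $P_4$ to $c'$. In all cases, next raise $P_3$ to $b'$.
- If it is lower, choose $m'\in[b,a']$. Raise $P_2$ to $m'$, then $P_1$ to $m'$, then both jointly to $a'$. In all cases, next raise $P_2$ to $b'$.

Choose $m$ and $m'$ so that $F_0(a,b,m,c')$ and $F_2(a,m',b',c')$ equal $\min(F_d^+,\max(F_d,v_d))$, for $d=0$ and $d=2$ respectively. Replace each joint rise by small alternating rises, the upper component first. This gives a proper $4$-system, and the observations above show that its exponents are $(v,w)$. ∎

The inequalities (1) follow by looking at limit states. Since $U_1\ge1$, $U_2\ge2U_1$ and $2U_0\ge U_1$, the first three hold. For the last two, use
$$U_0+1-U_1=\frac1{1+x}=\frac{U_1}{U_2},$$
first at a limit state with $U_0=\gamma$ and then at one with $U_1=\beta$.

From now on, (1) holds and $\beta>1$. Each $F_d$ increases with each of $x,l,y$, and
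$$F_1=U_1(x,l)\,U_1(l,y)=U_0(x,l)(1+y)=\frac{x}{1+x}\,U_2(l,y),\tag{3}$$
$$F_0=\frac{yF_1}{1+y+F_1},\qquad 1+F_2=(1+x)(1+F_1).\tag{4}$$
By (4), a triple stays in $\mathcal O$ when $x$, $F_1$ and $y$ decrease.

Let $\psi(y)$ be the least $x\ge1$ with $\varphi(x)\le y$. Put
$$A(x)=\bigcup_{(x,l,y)\in K}[\psi(y),\eta(ly)].$$
Each of these intervals contains $l$. As $K$ is convex and compact, $A$ maps intervals to intervals. We write $A(x)=[e(x),f(x)]$ when it is not empty. Note that $x\in E(t)$ means $e(x)\le t$.

Let $H(x)$ be the set of $z$ for which some $m\in[\zeta(x),z]$ gives $F_0\le v_0$ and $F_1\le v_1$ at $(1,x,m,\zeta(z))$. Eliminating $m$, we find that $H(x)$ is defined by $z\ge\zeta(x)$ and (2). Hence it is an interval contained in $[\zeta(x^+),h(x^+)]$. If $K\ne\emptyset$, then $v_1\ge2\gamma\ge1$ by (3), so $h$ is non-decreasing.

The state $(x,\varphi(x))$ will be called the *node* $x$.

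**Lemma 2.** *Consider an admissible stage from a state $(x,y_0)$ to an abscissa $z$.*

(a) *If it has no lower jump, then $z\in H(x)$.*

(b) *Otherwise there is $(x,l,y)\in K$ with $l\ge y_0$ and $z\in[\psi(y),\eta(ly)]$, and all ordinates after the first lower jump are at most $y$.*

*Conversely, an admissible stage leads exactly to the node $z$ in the following cases:*

(c) *from any admissible state $(x,y_0)$, if $(x,l,y)\in K$, $l\ge y_0$ and $z\in[\psi(y),\eta(ly)]$;*

(d) *from the node $x$, if $z\in H(x)$ and $z\le\rho$, where $\rho$ is the largest first coordinate in $K$.*

*Proof.* For (a), let $(1,x,m,W)$ be the first peak. Then $\zeta(x)\le m\le z$ and $\zeta(z)\le W$.

For (b), let $(x',y)$ be the state after the first lower jump. The triple $(x,y_0,y)$ is coordinatewise at most the first peak. The triple $(x,x',y)$ is at most the peak of the first lower jump. So $l=\max(y_0,x')$ gives a point of $K$. Afterwards, neither $c/b$ nor $c/a$ increases.

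For (c), we use a jump which is both upper and lower. If $z\le l$, take the peak $(x,l,\varphi(z))$. Otherwise put $l'=\max(l,\alpha-\zeta(z))\le z$ and $y'=\zeta(z)/l'$. Then $y'\le y$ and $\alpha\le U_2(l',y')\le U_2(l,y)$. We jump to the state $(l',y')$ with peak $(x,l',y')$, and then slide to $z$.

For (d), jump to $(1,m,\zeta(z))$ and slide. The intermediate state has $U_2\ge\zeta(x)+x\ge\alpha$. At the peak, $F_2\le z+2\zeta(z)\le v_2$, since $x_1\le z\le\rho$. ∎

## 3. Necessary conditions.

Put $\lambda=\sqrt\beta$.

**Lemma 3.** *Consider a block with one marked jump, in which $U_2\ge2\lambda$, $U_0\ge\lambda/2$ and $F_2\le v_2+1$ throughout. By omitting intermediate states, one can turn it into a block with at most $N$ jumps, keeping the marked jump and increasing none of the maxima of the $F_d$.*

*Proof.* Replace by slides the unmarked jumps which are neither upper nor lower, and merge consecutive slides. The unmarked jumps left are first upper only, then at most one is both, and then they are lower only. We merge certain pairs of successive unmarked jumps.

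Suppose that two upper-only jumps lead from $(a,b,c)$ to $(a,b',c')$, with $c'\le\lambda b$. Put $x=b/a$. The direct jump has
$$F_1\le\frac{2\lambda x}{1+x},\qquad F_0\le\frac{\lambda x}{1+2x},$$
and its $F_2$ is at most that of the second jump. The first lower jump of the block has a peak $(x',l,y)$ with $x'\ge x$, $U_2(l,y)\ge2\lambda$ and $U_0(l,y)\ge\lambda/2$. Its $F_1$ and $F_0$ are therefore at least the two displayed bounds.

Suppose that two lower-only jumps lead from $(a,b,c)$ to $(a',b',c)$, with $b'\le\lambda a$. Put $y=c/b'$. The direct jump has
$$F_1\le\lambda(1+y)/2,\qquad F_2\le\lambda(2+y),$$
and its $F_0$ is at most that of the first jump. The last upper jump of the block has a peak $(x,l,y')$ with $y'\ge y$, $U_0(x,l)\ge\lambda/2$ and $U_2(x,l)\ge2\lambda$. Again its values are at least the displayed bounds.

Merge such pairs as long as possible. Afterwards, three successive unmarked upper-only jumps multiply $b$ by more than $\lambda$. Three successive unmarked lower-only jumps do the same to $a$. Since $c/a\le v_2$ before every jump, each run has at most $2+3\log v_2/\log\lambda$ jumps. There are at most three runs and two further jumps. ∎

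Now let $\Theta$ have $\hat\omega_d=w_d$ and $\omega_d\le v_d$. Cut its chain into blocks with origins $s_n$. By Lemma 3 and compactness, any fixed number of consecutive blocks has admissible limits along subsequences, after shortening and scaling. We call these *limit blocks*.

We know when $U_0$ and $U_2$ can increase or decrease, and $U_1$ does not increase under moves fixing $a$ and $c$. Marking suitable jumps therefore yields three limit blocks, containing respectively:

- (i) a state with $U_2=\alpha$ just after a lower jump;
- (ii) a state with $U_0=\gamma$ just before an upper jump;
- (iii) a state with $U_1=\beta$ just before an upper or lower jump.

Put $s_-=\liminf s_n$ and $\xi=\min(x_1,s_-)$. Call $t$ *good* if $R(t)$ meets $E(t)$. Since $M$ and $h$ are upper semicontinuous, the good numbers form a closed set. Lemma 2 gives two facts about a limit block.

- If its pivot is at least $t$, its end is at most $M(t)$.
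- If its origin lies in $[t,M(t)]$, the origins of all its stages lie in $R(t)$. If moreover its end is at most $t$, then $t$ is good.

In particular, all limit origins and ends lie in $[\xi,M(\xi)]$. Also, $t$ is good as soon as three consecutive limit origins satisfy $s,s'\ge t\ge s''$. Thus $s_-$ is good. The pivot of the block (i) lies in $E(x_1)$ by Lemma 2(b), so every $t\in[x_1,s_-]$ is good. Hence $\xi$ is good.

Let $\theta\le M(\xi)$ be maximal such that all of $[\xi,\theta]$ is good. Then (R1) holds. We claim that

$$\textit{every limit block has its pivot or its end at most }\theta.\tag{5}$$

Otherwise both exceed some $t>\theta$ which is not good, and then $t>s_-$. For large $n$, no two consecutive $s_n$ exceed $t$, or we would obtain $s,s'\ge t\ge s''$ in the limit. Our block ends in $(t,M(t)]$, so the next limit block ends at most at $t$. This makes $t$ good, a contradiction.

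The block (ii) has pivot $r\ge x_2$ in $R(\xi)$. By (5), either $r\in E(\theta)$ or $x_2\le\theta$. In the second case, take $\tau\in R(x_2)\cap E(x_2)$ and note that $R(x_2)\subset R(\xi)$. This proves (R2).

Suppose that $\theta<x_1$, so that $x_1>1$. Observe that

$$\textit{an admissible lower-only jump starts from an ordinate at least }\zeta(x_1),\tag{6}$$

because $c/b\ge c/a'$. The state in (iii) is a node $x\in[x_1,x_2]$, with ordinate at most $\varphi(x_1)<\zeta(x_1)$. It therefore begins a stage. The pivot of its block exceeds $\theta$, so it lies in $E(\theta)$ by (5). This proves (R3), and the necessity in Theorem 1.

If $\omega_d=v_d$, mark jumps along which $\liminf F_d^+\ge v_d$. Take a limit of their blocks, together with two blocks on each side. With (5), this gives the necessity in Theorem 2.

## 4. The inverse problem.

In Sections 4–7, we fix a recurrent pair $(\xi,\theta)$. By (R1) or (R2),

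$$E(x_j)\ \textit{ contains a number }\ge x_j\qquad(j=1,2).\tag{7}$$

Put $y_j=\varphi(x_j)$ and $n(x)=\zeta(x)/(1+x)$. On $[x_1,x_2]$ we have
$$\varphi(x)=\beta-1+\frac\beta x,\qquad n(x)=\beta-1+\frac1{1+x}=\frac{\beta\varphi(x)}{1+\varphi(x)}.$$
On this interval, $\varphi$ contracts by the factor $1/\beta$ in the coordinate $1/(1+x)$. Since $y/(1+y)^2$ decreases for $y\ge1$, we also get
$$n(x)(1+\varphi(r))\le n(r)(1+\varphi(x))\qquad(x_1\le x\le r\le x_2).\tag{8}$$

**Lemma 4.** *We have $(x,\varphi(x),y_2)\in\mathcal O$ for $x\in[x_1,x_2]$, and $H(x)=[\zeta(x),h(x)]\ne\emptyset$ for $x\in[x_1,\rho]$.*

*Proof.* By (7), some point of $K$ has $y\ge y_1$. By (3), it has $F_1\ge S_0:=\max(\beta^2,\gamma(1+y_1))$. Hence every triple with $y\le y_1$ and $F_1\le S_0$ satisfies the constraints on $F_0$ and $F_1$.

By (8) with $r=x_2$, this applies to $(x,\varphi(x),y_2)$. The value $F_2=x+\zeta(x)(1+y_2)$ increases with $x$, so it is at most $v_2$ by (7) with $j=2$.

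It remains to show that $z=\zeta(x)$ lies in $H(x)$. Consider the triple $(x,\varphi(x),\varphi(z))$. If $z\le x_2$, it has $F_1=\beta(1+z)/(1+x)\le\beta^2$. If $z\ge x_2$ and $x\le x_3$, it has $F_1\le n(x_1)(1+y_2)\le S_0$. If $x>x_3$, it equals $(x,1,1)$, which lies in $\mathcal O$ since $x\le\rho$. ∎

Let $x_1\le u\le u'$ and $k\ge1$. Lemma 4 shows that

$$z\in[\zeta^k(u),h^k(u')],\ z\le\rho\ \Longrightarrow\ z\in H(x)\ \text{ for }\ x=\min(\eta(z),h^{k-1}(u')).\tag{9}$$

Here $x\le\rho$ and $x\in[\zeta^{k-1}(u),h^{k-1}(u')]$, so (9) can be iterated.

**Lemma 5.** *Let $(r,l,y)\in K$ and $x_1\le x\le r$. There is $(x,l',y')\in K$ with $l'y'\ge ly$ and $F_1(x,l',y')\ge F_1(r,l,y)$, such that either*

(a) $y'=y$, *or*

(b) $x<x_2$, $l'=\varphi(x)$ *and* $y'\ge y_2$.

*Proof.* Put $S=F_1(r,l,y)$. If $U_0(r,l)\ge n(x)$, keep $y$ and choose $l'$ so that $F_1=S$. Then $l'\ge\max(l,\varphi(x))$, and we are in case (a). This always happens if $x\ge x_2$, since $n$ is non-decreasing there.

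Otherwise, define $y''$ by $n(x)(1+y'')=S$. Put $l'=\varphi(x)$ and $y'=\max(y'',y_2)$. The triple lies in $\mathcal O$, by (4) or by Lemma 4. From (3) we get $U_2(l',y')\ge\alpha$ and $U_1(l',y')\ge S/\beta\ge\beta$. This gives $y'\ge\varphi(l')$ if $l'\le x_2$, and $y'\ge y_2$ gives it if $l'>x_2$.

Finally, put $q=r/(1+r)$ and $\delta=n(x)-U_0(r,l)$. Then $0<\delta\le q-x/(1+x)$, so
$$l'y''=(qly-\delta)\,\frac{1+x}x\ge\frac{qly-\delta}{q-\delta}\ge ly .\qquad∎$$

An *$\varepsilon$-chain* is a finite chain in which the bounds on the $U_d$ and $F_d$ hold up to $\varepsilon$. We shall glue such chains with errors tending to zero, much as in [13].

The gluing rests on the following remark. Suppose that a chain begins with an upper jump. We may replace its first state by any coordinatewise smaller one, using the new value of $a$ until the first lower jump. After scaling, such a chain can thus be started from any nearby state, with an arbitrarily small extra error. If it is admissible, it can also be started, with no error, from the node with the same abscissa.

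Let $\mathcal S(t)$ be the set of $x$ with the following property: for every $\varepsilon>0$, some $\varepsilon$-chain leads from a node of $[t,t^+]$ to within $\varepsilon$ of the node $x$. This set is closed and contains $[t,t^+]$. By Lemma 2, it contains $A(x)$ and $H(x)\cap[1,\rho]$ whenever it contains $x$.

## 5. Filling the holes.

Fix $t\in[\xi,\theta]$, and write $s=t^+$ and $\mathcal S=\mathcal S(t)$. A *hole* is a connected component of $[t,M(t)]\setminus\mathcal S$. Let $r\ge s$ be any element of $E(s)$; one exists by (R1) or (7).

**Lemma 6.** *If there are holes, they all lie in $(s,e(s))$, and*
$$e(s)\le\min\{\varphi(s),\,x_2,\,r,\,\beta+1\}.$$
*No hole contains $\beta$.*

*Proof.* By Lemma 5, $A(s)$ is not empty and $f$ is non-increasing on $[s,\rho]$. Hence $[e(s),M(t)]\subset[t,s]\cup A([t,s])\subset\mathcal S$.

Assume that there is a hole, so that $e(s)>s$. Apply Lemma 5 to $s$ and to a point $(r,l,y)\in K$ with $y\ge\varphi(s)$. We must be in case (b). We obtain $(s,\varphi(s),y')\in K$ with
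$$y'\ge y_2,\qquad n(s)(1+y')\ge n(r)(1+\varphi(s)).$$
So $e(s)\le\min(\varphi(s),x_2)$, and $e(s)\le r$ by (8).

If $s\ge\beta/2$, then $\varphi(s)\le\beta+1$. Otherwise $\beta>2$, and
$$1+y'\ge\frac{(\beta-1)(\beta+2)}{\beta-1/2}\ge\frac{\beta(\beta+2)}{\beta+1}.$$
This again gives $e(s)\le\beta+1$.

Suppose that a hole $(u,u')$ contains $\beta$. For $x=u$ and $x=u'$, Lemma 5 shows that $\varphi(x)\in A(x)$ or $\varphi(x)<s$. So neither $\varphi(u)$ nor $\varphi(u')$ lies in the hole. Since $\varphi(u')<\beta<\varphi(u)$, the hole is contained in its image under the contraction $\varphi$. This is impossible. ∎

The next lemma is the main point of the proof.

**Lemma 7.** *Every hole $(u,u')$ satisfies $h(u)\ge\zeta(u')$.*

*Proof.* Put $z=\zeta(u')=\beta+(\beta-1)u'$.

*First case: $u\ge\beta$.* By Lemma 6, $z\le\beta^2+\beta-1$. Also $\gamma\le n(\beta)=\beta^2/(1+\beta)$. Hence each of $z$, $\beta+(\beta-1)z$ and $\gamma(1+z)$ is at most $\beta^3$, and
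$$\zeta(z)\le\beta^3\le\beta\zeta(u).$$
The quadruple $(1,u,\beta u,\beta\zeta(u))$ has $F_1=\beta^2$ and $y=\varphi(u)\le y_1$. As in Lemma 4, it satisfies the constraints on $F_0$ and $F_1$. Since $\beta u\ge\zeta(u)$ and $\zeta(\beta u)\le\beta\zeta(u)$, we get $h(u)\ge\eta(\beta\zeta(u))\ge z$.

*Second case: $u<\beta$.* Then $u'\le\beta$. We have $s<\beta<\varphi(s)\le f(s)$, so $\beta\in\mathcal S$.

We also have $r>\beta$. Otherwise $r\in A(s)\subset\mathcal S$, and $A(r)\supset[s,\varphi(r)]$ would cover the hole.

By Lemma 5, $A(\beta)$ is not empty, and $f(\beta)\ge\varphi(\beta)\ge\beta\ge u'$. Let $x$ be the largest element of $\mathcal S\cap[\beta,r]$ with $f(x)\ge u'$. The interval $A(x)$ avoids the hole, so $e(x)\ge u'$. Hence $x<r$, and $x<x_2$ by Lemma 5.

Put $r'=\min(r,\zeta(x))>x$. Then $r'\in E(u)$. This is clear if $r'=r$. Otherwise $r'\in\mathcal S$ by Lemma 4, and it follows from the maximality of $x$.

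Choose $(r',l,y)\in K$ with $y\ge\varphi(u)$, and write its $F_1$ as $S=\beta^2\mu$, where $\mu\ge1$. When Lemma 5 is applied to this point and to $x$, case (b) occurs, with $y'\le\varphi(u')$. Therefore
$$n(r')(1+\varphi(u))\le S\le n(x)(1+\varphi(u')).$$
Define $q_0\le q_1<1$ and the functions $g_0\le g_1$ by
$$\beta q_0=\max\Big(\gamma,\ \beta-1+\frac1{1+\zeta(x)}\Big),\qquad \beta q_1=n(x),\qquad g_j(\mu)=\frac{q_j}{\mu-q_j}.$$
Since $n(r')\ge\beta q_0$, the bounds on $S$ give $u\ge g_0(\mu)$ and $u'\le g_1(\mu)$.

We shall prove that
$$z+\zeta(z)\le S(1+u).\tag{10}$$
This suffices: the quadruple $(1,u,z,\zeta(z))$ then has $F_1\le S$ and last ratio $\varphi(z)\le y$, so $z\in H(u)$ by (4).

If $\zeta(z)=z$, then (10) follows from $z\le\beta^2$. Otherwise $z+\zeta(z)=T(z)$, where $T$ is one of the two functions $\beta(1+Z)$ and $Z+\gamma(1+Z)$. Both have slope at least $\beta$. Put $Z(\mu)=\beta+(\beta-1)g_1(\mu)$. It is enough to show that
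$$D(\mu):=\beta^2\mu\,(1+g_0(\mu))-T(Z(\mu))\ge0\qquad(\mu\ge1).$$

At $\mu=1$ we have $g_1=\varphi(x)$. With $\Delta=(\beta-1)(1-\beta/x)\ge0$, we find
$$Z(1)=\beta^2-\Delta,\qquad \zeta(x)=\beta^2+x\Delta.$$
Since $x\le\zeta(x)$, it follows that
$$1+Z(1)\le\beta^2\Big(1+\frac1{\zeta(x)}\Big)\le\beta(1+g_0(1)).$$
This gives $D(1)\ge0$ for the first choice of $T$. For the second, use in addition $Z(1)\le\beta^2$, $\gamma\le\beta q_0$ and $q_0(1+g_0(1))=g_0(1)$.

Finally, $g_1^2\le\beta^2\le\zeta(x)$ for $\mu\ge1$, and $(\beta-1)/n(x)=1-1/\zeta(x)$. Hence
$$D'(\mu)\ge\beta^2(1-g_0^2)+\beta(\beta-1)\frac{g_1^2}{q_1}
=\beta^2\Big(1-g_0^2+g_1^2-\frac{g_1^2}{\zeta(x)}\Big)\ge0.\qquad∎$$

Thus $H(x)\subset H(u)\cup H(u')$ for every $x$ in a hole $(u,u')$. Together with (9), this proves that

$$\textit{every point of }R(t)\cap[1,\rho]\textit{ outside the holes lies in }\mathcal S(t).\tag{11}$$

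By Lemma 6, this applies to all of $R(t)\cap E(t)$.

## 6. The construction.

Call a state *returning* if, for every $\varepsilon>0$ and every node of $[\xi,x_1]$, some $\varepsilon$-chain beginning with an upper jump leads from the state to that node.

**Lemma 8.** *An admissible state $(x,y_0)$ is returning if there is $(x,l,y)\in K$ with $l\ge y_0$ and $y\ge\varphi(\theta)$. In particular, the nodes of $E(\theta)$ are returning. So are the nodes of $[x_1,\theta]$.*

*Proof.* Fix $\varepsilon$. Say that $t\in[\xi,\theta]$ is *reached* if $\varepsilon$-chains lead from the given state to every node of $[t,t^+]$.

There is $\delta>0$ with the following property. For $(x,l,y)\in K$, put $t'=\max(\xi,\psi(y)-\delta)$. Then replacing $y$ by $\max(y,\varphi(t'))$ increases each $F_d$ by at most $\varepsilon/2$. By Lemma 2(c), the modified triple leads to every node of $[t',t'^+]$.

Hence some $t\in[\xi,\theta]$ is reached; for a node of $[x_1,\theta]$ this is trivial. If $t$ is reached, (R1) and (11) give $r\in E(t)\cap\mathcal S(t)$. Applying the preceding paragraph at the node $r$, we reach some $t'\le\max(\xi,t-\delta)$. After finitely many repetitions, $\xi$ is reached. ∎

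From now on, $\mathcal S$ and the holes refer to $t=\xi$. For each of $U_0,U_1,U_2$ we produce $\varepsilon$-chains on which its lower bound is attained up to $\varepsilon$. These chains start in $[\xi,x_1]$ and end at any prescribed node of that interval.

*The value $\alpha$.* Every node of $[\xi,x_1]$ has $U_2=\alpha$.

*The value $\gamma$.* Let $\tau_0$ be the least element of $R(\xi)\cap[x_2,\infty)$. It equals $x_2$ or some $\zeta^k(x_1)$. So $\tau_0\le x_3$, and the node $\tau_0$ has $U_0=\gamma$. It lies in $E(\theta)$ by (R2) and Lemma 5, and in $\mathcal S$ by (11).

*The value $\beta$.* We need a returning node in $\mathcal S\cap[x_1,x_2]$. If $\theta\ge x_1$, take $x_1$. Otherwise, the node $x$ of (R3) is returning by (9). If $x$ lies in a hole, then $k\ge1$ by Lemma 6, and Lemma 7 lets us replace $x$ by an endpoint of the hole.

Now concatenate these chains along a sequence $\varepsilon\to0$. There are infinitely many upper and lower jumps, and eventually $c/a\ge\lambda>1$. Hence $a\to\infty$. Lemma 1, with $\limsup F_d$ in place of $v_d$, completes the proof of Theorem 1.

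## 7. Attaining the ordinary exponents.

The chains in Theorem 2 may start inside a hole. The next lemma deals with this case.

**Lemma 9.** *Assume that there are holes, and put $u_1=e(x_1)\le\min(y_1,x_2)$.*

(a) *If $x\in[x_1,u_1)$, $l\ge\varphi(x)$ and $(x,l,y)\in\mathcal O$, then $y<y_1$. If $(u_1,l,y)\in K$, then $y\le y_1$.*

(b) *If $(x,l,y)\in K$ and $x\in[x_1,y_1]$, then $(1+1/\alpha)\,xl(1+y)<v_2$. Hence $F_2<v_2$ at this point, and $F_2^+<v_2$ for every admissible jump with this peak.*

*Proof.* (a) If $y\ge y_1$, then $(x,\varphi(x),y_1)\in\mathcal O$. By (8) and (4), $(x_1,y_1,\varphi(x))\in\mathcal O$. This point lies in $K$, since $x\le y_1$. So $u_1\le x$, a contradiction. The second assertion follows from the convexity of $K$.

(b) Let $r\ge x_1$ lie in $E(x_1)$. We first show that $f(x_1)<r$. Otherwise $r\in A(x_1)\subset\mathcal S$ and $r\le M(\xi)$.

Take a hole $(u,u')$ of maximal length in the coordinate $1/(1+x)$. Let $z$ be the largest element of $\mathcal S\cap[x_1,r]$ with $f(z)\ge u'$. Then $e(z)\ge u'$, so $z<r$, and $u'\le\varphi(z)$ by Lemma 5. All of $\mathcal S\cap(z,r]$ lies in the closed set $E(u)$. Its infimum $z'$ therefore exceeds $z$, and $\varphi(z')\le f(z')\le u$. Thus $(z,z')$ is a hole whose image under $\varphi$ contains $(u,u')$. This contradicts maximality.

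Now apply Lemma 5 to $(x,l,y)$ and $x_1$, obtaining $(x_1,l',y')$. We have $l'\le\eta(l'y')<r$. Put $L=\max(x_1,\varphi(r))$. Using (3) and $x_1(1+y_1)=\beta(1+x_1)$, we get
$$xl(1+y)\le(1+y_1)F_1(x_1,l',y')=\beta\,U_2(l',y')<\beta(r+\zeta(r))\le\beta r(1+L).$$
Since $r\in E(x_1)$, formulas (3) and (4) give $(r,L,y_1)\in\mathcal O$. Hence $r(1+L+Ly_1)\le v_2$. It remains to note that
$$\beta(1+1/\alpha)(1+L)\le1+L+Ly_1 .$$
Both sides equal $1+\alpha$ at $L=x_1$, and their slopes in $L$ are $\beta+1/(1+x_1)$ and $\beta+\beta/x_1$.

The last assertion follows because $a'\le(b'+c')/\alpha$ in an admissible state. ∎

Assume the hypothesis of Theorem 2, and fix $d$. We shall find an admissible chain from a node of $\mathcal S$ to a returning state, beginning with an upper jump and containing a jump with $F_d^+\ge v_d$. Inserting these three chains into the construction of Section 6 and applying Lemma 1 will finish the proof.

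We may suppose that the distinguished jump is upper if $d=0$, by passing to the first jump of its stage. We may suppose it lower if $d=2$, by passing to the next lower jump.

By condition 2, one of any two consecutive blocks ends at most at $\theta$. By Lemmas 2(b) and 8, the last stage of such a block starts from a returning state.

Let $x_0$ be the origin of the stage containing the distinguished jump. If $x_0\in\mathcal S$, we follow the given chain from the node $x_0$ into the fourth or fifth block, and we are done.

Suppose that $x_0\notin\mathcal S$. Then no earlier stage has its origin in $\mathcal S$. By (11), all these origins, and $x_0$, lie in holes. One of the first two pivots lies in $E(\theta)$. As $E(\theta)$ is an interval containing $\tau$, we obtain
$$[u_1,x_2]\subset E(\theta).$$
By Lemma 9(a), all ordinates after the first jump of our stage are less than $y_1$.

Put $m^*=(v_1-v_0)/(1+v_0)$. For a quadruple with $P_1+P_2=1$ and $F_1=v_1$, the inequality $F_0\le v_0$ is equivalent to $P_3\ge m^*$.

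*The case $d=2$.* By (6), the distinguished jump is also upper, so its peak is a point of $K$ with first coordinate $x_0$. This contradicts Lemma 9(b), so the case does not occur.

*The case $d=0$.* Since $F_0\le v_0\le F_0^+$, some quadruple $(1,x_0,m,W)\in\mathcal O$ with $m\ge\zeta(x_0)$ has $F_0=v_0$. Hence $n(u_1)\le n(x_0)\le m^*$.

Choose $(u_1,l,y)\in K$ with $y$ maximal. Then $\varphi(\theta)\le y\le y_1$. By maximality and Lemma 9(b), $F_0=v_0$ or $F_1=v_1$ at this point. If only the second equality held, we would have $U_0(u_1,l)>m^*\ge n(u_1)$. We could then decrease $l$ and increase $y$ with $F_1$ fixed, staying in $K$.

So $F_0=v_0$. This peak leads from the node $u_1\in\mathcal S$ to the node $\psi(y)\in[x_1,\theta]$, which is returning.

*The case $d=1$.* The distinguished peak $(x,l,y)$ has $F_1=v_1$. Also $x\ge x_1$, since either $x=x_0$ or the jump starts from an ordinate less than $y_1$. By (4),
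$$p:=\frac1{1+x_1}\ \ge\ p^*:=\frac{1+v_1}{1+v_2}.$$
Put $m=\max(m^*,n(x_1))$. The quadruple $(p,1-p,m,v_1-m)$ satisfies $F_0\le v_0$, $F_1=v_1$ and $F_2\le v_2$. Let $(x_1,l',y')$ be its ratios. We check that it lies in $K$.

If $m=n(x_1)$, compare it with the point $(x_1,y_1,\cdot)$ of $K$ found in the proof of Lemma 6. It lies in $K$, and $y'\ge y_2$.

If $m=m^*$, then $y'\ge y\ge1$. The chain given for $d=2$ supplies a quadruple $(a,a'',b',c')\in\mathcal O$ with $F_2=v_2$ such that the state $(a'',b',c')$ is admissible. Scale it to have sum $1+v_1$. Then
$$a=p^*,\qquad a''\ge1-p^*,\qquad c'\le v_1-m^*.$$
The triple $(1-p^*,m^*,v_1-m^*)$ has the same sum as $(a'',b',c')$, with first entry no larger and last entry no smaller. It therefore satisfies the lower bounds on $U_0,U_1,U_2$. So does $(1-p,m^*,v_1-m^*)$, as required.

In both cases our peak leads from the node $x_1$ to the node $z=\psi(y')\ge u_1$. In the first case $z\le x_2$, so $z\in E(\theta)$. In the second case $z\le\psi(y)\le r$, where $r$ is the pivot of the block containing the next stage of the given chain. By condition 2, either $r\le\theta$ or $r\in E(\theta)$. Thus $z\in[x_1,\theta]\cup E(\theta)$, and the node $z$ is returning.

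This completes the proof of Theorem 2.

## 8. The corollaries, and infinite exponents.

*Proof of Corollary 1.* On the stated region we can use a single $N$. Consecutive slides can be merged, so the criterion of Theorem 2 is a first-order formula over the ordered field $\mathbf R$. The Tarski–Seidenberg theorem gives both assertions. The case $\beta=1$ was described in Section 1. ∎

Write $\bar\zeta(x)=\beta+(\beta-1)x$ and $\bar\varphi(x)=\bar\zeta(x)/x$.

*Proof of Corollary 2.* We may assume $\beta>1$ and $\omega_2<\infty$. By (R1), some $(r,l,y)\in K$ has $l,y\ge\bar\varphi(r)$. With $p=1/(1+r)$, this gives
$$1+\omega_2\ge\frac{\beta^2}{1-p}+\frac{\beta^2-\beta+1}p\ge\big(\beta+\sqrt{\beta^2-\beta+1}\big)^2 .$$
For equality, take $x=\beta/\sqrt{\beta^2-\beta+1}$ and $y=\bar\varphi(x)\ge x$. Repeat the jump from the state $(x,y)$ to itself with peak $(x,y,y)$, and apply Lemma 1. ∎

*Proof of Corollary 3.* Fix $\beta\ge3$, and put $I_k=[(\beta-1)^{k+1},(\beta+2)^{k+1}]$. Let $X_\beta$ be the set of $r$ for which some point has
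$$\hat\omega_1=\beta,\qquad \omega_1=\beta^2,\qquad 1+\omega_2=(1+\beta^2)(1+r).$$
We claim that $X_\beta$ is contained in $\bigcup_{k\ge0}I_k$ and meets every $I_k$.

Take such a point. By (3), every $(x,l,y)\in K$ has $U_1(x,l)=U_1(l,y)=\beta$. Hence $x\in[x_1,x_2]$ and $A(x)=\{\bar\varphi(x)\}$. By (7), $x_1>\beta-1$, so every admissible block ends in $I_0$.

The peak of an upper jump has $y\le\beta^2/\gamma-1<\beta+1<\zeta(x_1)$. By (6), every lower jump is then upper, and it has $F_1=\beta^2$ and $F_2^+=F_2$. Theorem 2 with $d=2$ shows that $r$ is the pivot of a block with origin in $I_0$. By (2), $z\in H(x)$ implies $(\beta-1)x\le z\le(\beta+1)(x+1)$. Thus $H(I_k)\subset I_{k+1}$, which proves the inclusion.

Conversely, the equation $r=\bar\zeta^k(\bar\varphi(r))$ has a solution $r\ge\beta$, and it lies in $I_k$. Put $z_i=\bar\zeta^i(\bar\varphi(r))$. Pass through the states $(1,z_i,z_{i+1})$, for $0\le i\le k$, by upper-only jumps. Then jump to $r\,(1,z_0,z_1)$, and repeat.

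All these states have $U_1=\beta$. All the peaks have $F_1\le\beta^2$, with equality at the last one, where $F_2$ is largest. Lemma 1 gives $r\in X_\beta$.

For any $k$, the intervals $I_0,\dots,I_k$ are disjoint once $\beta$ is large. So the number of components of $X_\beta$ is unbounded. This is impossible for the fibres of a semi-algebraic set. ∎

It remains to account for infinite exponents. By [13, Corollaries 7.2 and 8.5], the full spectrum is closed in $[0,\infty]^6$, and the points given by proper self-similar systems are dense in it (see also [10, Section 3]). For such a system, $P_1(q)/q$ stays away from $0$, so all six exponents are finite. The full spectrum is therefore the closure of $\Sigma$.
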